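\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{enumerate}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{observation}[theorem]{Observation}

\newcommand{\dagw}{\mathit{dagw}}
\newcommand{\kw}{\mathit{kw}}
\newcommand{\Succ}[2]{\mathit{Succ}_{#1}(#2)}
\newcommand{\supp}{\mathit{supp}}
\newcommand{\med}{\mathit{med}}
\newcommand{\bd}{\partial}

\begin{document}

\title{\bf The Cost of Monotonicity in Directed Graph Searching}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider how many cops are needed to catch a robber in a directed graph if they may never give up ground that they have gained.
The number of cops needed for such a monotone strategy is the DAG-width of the graph when the robber is visible, and its Kelly-width when he is invisible and inert.
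For both games it has been open whether this number is bounded by any function of the number $k$ of cops that win without the restriction.
We answer both questions.
In the visible game, $O(k^2)$ cops always have a monotone winning strategy.
The proof turns an arbitrary winning strategy into a relaxed form of a decomposition tree into strongly connected subgraphs, and then descends this decomposition.
In the inert game there is no bound: we construct digraphs on $n$ vertices where five cops win, but a monotone strategy needs $\Omega(\log n/\log\log n)$ cops.
These digraphs have DAG-width at most five, so they also refute the conjecture of Hunter and Kreutzer that DAG-width and Kelly-width are within constant factors of each other.
\end{abstract}

\section{Introduction}
\label{sec:intro}

Many width parameters of graphs count the cops that are needed to catch a robber.
A winning strategy yields a decomposition of the graph when it is \emph{monotone}, that is, when the part of the graph available to the robber never grows.
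In undirected graphs this requirement costs nothing, whether the robber is visible~\cite{ST93} or invisible and inert~\cite{DKT97}, and both games characterize treewidth.
In directed graphs (digraphs) the same two games define DAG-width~\cite{BDHKO12} and Kelly-width~\cite{HK08}, which were introduced to carry treewidth-based algorithms over to problems such as parity games.
Here monotonicity does cost extra cops~\cite{KO11}, and the question is how many.

We write $\Succ{G}{A}$ for the set of vertices reachable in $G$ from a vertex or a vertex set $A$, including $A$ itself.
In both games, $k$ cops occupy sets $X_0=\emptyset, X_1, X_2,\ldots$ of at most $k$ vertices each of a digraph $G=(V,E)$.

\begin{definition}[Visible game]
The robber chooses a vertex $v_0$. In position $(X_t,v_t)$ the cops announce $X_{t+1}$, and the robber moves to a vertex $v_{t+1}\in\Succ{G-(X_t\cap X_{t+1})}{v_t}\setminus X_{t+1}$. The cops win if at some point he has no move. Their strategy is \emph{monotone} if $\Succ{G-X_{t+1}}{v_{t+1}}\subseteq\Succ{G-X_t}{v_t}$ throughout every play.
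\end{definition}

\begin{definition}[Inert game]
The robber is invisible, and moves only when a cop is about to land on him. His possible locations, the \emph{contaminated} vertices, are $\Gamma_0=V$ and
\[
\Gamma_{t+1}=\bigl(\Gamma_t\cup\Succ{G-(X_t\cap X_{t+1})}{\Gamma_t\cap X_{t+1}}\bigr)\setminus X_{t+1}.
\]
The cops win if some $\Gamma_t$ is empty. Their strategy is \emph{monotone} if $\Gamma_{t+1}\subseteq\Gamma_t$ for all $t$.
\end{definition}

The least number of cops with a monotone winning strategy is the DAG-width $\dagw(G)$ in the visible game~\cite{BDHKO12}, and the Kelly-width $\kw(G)$ in the inert game~\cite{HK08}.
The \emph{monotonicity problem} for either game asks whether this number is at most $f(k)$, for some function $f$, whenever $k$ cops can win.
Without such a bound, a large width does not imply that the robber can escape from few cops.

\subsection{Related work}

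\paragraph*{Monotonicity.}
Kreutzer and Ordyniak~\cite{KO11} showed that monotone strategies may need $4/3$ times as many cops in the visible game, and $7/6$ times as many in the inert game. They left open whether the cost is bounded.
Kaiser, Kreutzer, Rabinovich, and Siebertz~\cite{KKRS14} (see also~\cite{AKKRS15}) came closest to an answer for the visible game.
They call a strategy \emph{weakly monotone} if the robber can never return to a vertex where a cop was placed inside his strongly connected component, and they convert a weakly monotone strategy for $k$ cops into a monotone one for $O(k^2)$ cops.
For unrestricted strategies, the best upper bound that we know of is $O(k\log n)$ on digraphs with $n$ vertices, which follows from balanced separators~\cite{JRST01,Gru12}.
Bounded cost is known for an invisible robber who may move at any time, a game that corresponds to directed pathwidth~\cite{Bar06}.

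\paragraph*{DAG-width and Kelly-width.}
Hunter and Kreutzer~\cite{HK08} conjectured that the two parameters are within constant factors of each other.
The result on weak monotonicity gives $\dagw(G)=O(\kw(G)^2)$~\cite{KKRS14,AKKRS15}.
Whether Kelly-width is bounded by any function of DAG-width is listed as open by Hatzel, Kwon, Lee, and Wiederrecht~\cite{HKLW25}.

\paragraph*{Decomposition trees.}
An \emph{SCC-tree} of a strongly connected digraph has a split vertex at its root, and its subtrees are SCC-trees of the strongly connected components that remain when this vertex is deleted.
These are the elimination trees of cycle rank~\cite{Gru12}, and \L{}\k{a}cki~\cite{Lac13} used them for decremental reachability.
Georgiadis, Kosinas, and Tsokaktsis~\cite{GKT23} built fault-tolerant strong connectivity oracles on them.
Their query algorithm rests on one property: a strongly connected set either contains the current split vertex or passes intact to a child.
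It is therefore enough to keep information about reachability from and to each split vertex.

\subsection{Our contribution}

We search a digraph using a structure looser than an SCC-tree, which we call an \emph{SCC-cover}.
Its defining condition resembles this property.
The nodes of a cover may overlap and need not be strongly connected, and we bound the number of their out-neighbors instead of the height.
Every winning strategy in either game gives an SCC-cover. Our main work is to show that the cops can descend any SCC-cover monotonically.

\begin{theorem}
\label{thm:main}
If $k$ cops can win the visible game or the inert game on a digraph $G$, then $\dagw(G)\le 21k^2+39k+12$.
\end{theorem}

This solves the monotonicity problem for the visible game. It reaches the quadratic bound of~\cite{KKRS14} with no assumption on the given strategy, and its proof does not use that result.
It also yields an obstruction to small DAG-width, in the spirit of brambles.
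A \emph{$k$-refuge} is a nonempty family $\mathcal{F}$ of strongly connected vertex sets with the following property. If a vertex set $R$ has at most $k$ out-neighbors outside $R$ and contains a member of $\mathcal{F}$, then $R\setminus T$ contains a member of $\mathcal{F}$ for every set $T$ of at most $k$ vertices.

\begin{corollary}
\label{cor:refuge}
If $G$ has a $k$-refuge, then $\dagw(G)>k$. Otherwise, $\dagw(G)\le 21k^2+39k+12$.
\end{corollary}

For the inert game the answer is the opposite.

\begin{theorem}
\label{thm:kelly}
For every $d\ge 1$ there is a digraph $G_d$ with $2^{O(d\log (d+1))}$ vertices such that $\dagw(G_d)\le 5$ and five cops win the inert game on $G_d$, but $\kw(G_d)\ge d+2$.
\end{theorem}

Thus the cost of monotonicity in the inert game is unbounded, and Kelly-width is not bounded by any function of DAG-width.
In terms of the number $n$ of vertices, Theorem~\ref{thm:kelly} gives Kelly-width $\Omega(\log n/\log\log n)$. This is optimal up to the $\log\log n$ factor (Section~\ref{sec:lowtrees}).

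We use two further ideas from earlier work.
Uncrossing by submodularity is standard in monotonicity proofs~\cite{BS91,Bar06,KKRS14}.
In Lemma~\ref{lem:sweep} we omit the cops that would land inside a protected set, a device that Puchala and Rabinovich~\cite{PR11} used against several robbers.

\section{Preliminaries}
\label{sec:prelim}

All digraphs are finite and nonempty.
A vertex set $K$ is \emph{strongly connected} if it is nonempty and $G[K]$ is strongly connected. In particular, single vertices are strongly connected sets.
The maximal such sets are the strongly connected components (SCCs).
The \emph{boundary} $\bd_G A$ of a vertex set $A$ consists of the vertices outside $A$ that are the head of an edge with tail in $A$. We drop the subscript when the digraph is clear.

\begin{observation}
\label{obs:basic}
Let $A$ and $B$ be vertex sets.
\begin{enumerate}[(a)]
\item $|\bd(A\cup B)|+|\bd(A\cap B)|\le|\bd A|+|\bd B|$.
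\item Both $\bd(A\cup B)$ and $\bd(A\cap B)$ are contained in $\bd A\cup\bd B$.
\item If $B\subseteq A$, then $\bd B\setminus A\subseteq\bd A$.
\item A strongly connected set that meets $A$ is contained in $A$ or meets $\bd A$.
\end{enumerate}
\end{observation}

Part (a) holds because $|A\cup\bd A|$ is a coverage function of $A$, and hence submodular. The other parts follow directly from the definition.

\paragraph*{Territories.}
We describe monotone strategies through the \emph{territory} of the robber, which is initially $V$.
In one \emph{step} from a territory $P$, the cops \emph{delete} a set $X$ of vertices, at \emph{cost} $|\bd P\cup X|$.
If $P\subseteq X$, the robber is caught.
Otherwise he chooses any $v\in P\setminus X$, and the new territory is $P'=\Succ{G[P\setminus X]}{v}$. Note that
\begin{equation}
\label{eq:step}
P'\subseteq P\setminus X\qquad\text{and}\qquad \bd P'\subseteq\bd P\cup(X\cap P).
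\end{equation}

\begin{lemma}
\label{lem:territory}
Suppose that the cops can force a capture from $V$ within a bounded number of steps, each of cost at most $c$. Then $\dagw(G)\le c$, and $c$ cops win the inert game.
\end{lemma}
\begin{proof}
In the visible game, the cops stand on $\bd P$ while the robber is in $P$.
To carry out a step, they move to $\bd P\cup(X\cap P)$. The robber ends at some $v\in P\setminus X$, from which he can reach exactly $P'$.
The cops then move to the subset $\bd P'$ of their positions, which keeps him in $P'$.
Neither move enlarges the set that he can reach, so the strategy is monotone.

For the inert game, suppose that the cops stand on $\bd P$ and that $\Gamma$ is the contaminated set.
We show, by induction on the number of remaining steps, that they can reduce the contaminated set to a subset of $\Gamma\setminus P$.
They first move to $\bd P\cup(X\cap P)$. This can contaminate only vertices of $P$, and it leaves $\bd P\cup(X\cap P)$ clean.
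Then they treat each possible next territory $P'$ in turn.
By~\eqref{eq:step} the set $\bd P'$ is clean, so moving there contaminates nothing.
By induction they can clean $P'$ with no new contamination left at the end.
The sets $P'$ cover $P\setminus X$, which proves the claim. For $P=V$ we obtain a winning strategy.
\end{proof}

\paragraph*{Vertex orderings.}
Let $\prec$ be a linear order on $V$.
The \emph{support} $\supp_\prec(v)$ of a vertex $v$ is the set of vertices $u\prec v$ for which there is a path from $v$ to $u$ whose internal vertices are all larger than $v$.
We use the following form of the characterization of Kelly-width by elimination orderings, where vertices are eliminated from largest to smallest.

\begin{theorem}[\cite{HK08}; see also~\cite{MTV10}]
\label{thm:order}
For every digraph $G$, we have $\kw(G)=1+\min_{\prec}\max_{v}|\supp_\prec(v)|$.
\end{theorem}

\section{SCC-covers}
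\label{sec:covers}

List the nodes of an SCC-tree so that children precede their parents, and write down for each node its vertex set and its split vertex.
A strongly connected subset of a node that avoids the split vertex is then contained in an earlier node. SCC-covers satisfy the same condition.

\begin{definition}
\label{def:cover}
An \emph{SCC-cover} of $G$ is a sequence $(R_1,T_1),\ldots,(R_\ell,T_\ell)$ of pairs of vertex sets, with $R_\ell=V$, such that every strongly connected subset of $R_i\setminus T_i$ is contained in $R_j$ for some $j<i$.
We call $R_i$ a \emph{region} and $T_i$ its \emph{split set}.
The cover has \emph{order $k$} if $|\bd R_i|\le k$ and $|T_i|\le k$ for all $i$.
\end{definition}

\begin{lemma}
\label{lem:cover}
If $k$ cops win the visible game or the inert game on $G$, then $G$ has an SCC-cover of order $k$.
\end{lemma}
\begin{proof}
Consider the visible game.
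Sort the positions $(X,v)$ from which $k$ cops can win by the least number of moves in which they can force a capture, in nondecreasing order.
For each position, list the pair $(R,X')$, where $R=\Succ{G-X}{v}$ and $X'$ is an optimal move. We have $\bd R\subseteq X$.
Let $K\subseteq R\setminus X'$ be strongly connected, and let $v'\in K$.
The robber may answer $X'$ by moving to $v'$, so $(X',v')$ comes earlier in the list. Its region contains $K$.
Finally we append $(V,\emptyset)$. This is allowed because a strongly connected set that contains $v$ lies in the region of the winning position $(\emptyset,v)$.

Now consider a winning sequence $X_0,\ldots,X_q$ of the inert game, with $\Gamma_q=\emptyset$.
For $t<q$, let $Q_t=\Succ{G-(X_t\cap X_{t+1})}{\Gamma_t\cap X_{t+1}}$, so that $\bd Q_t\subseteq X_t$.
We list the pairs $(Q_t,X_{t+1})$ for $t=q-1,\ldots,0$, followed by $(V,\emptyset)$.
Given a strongly connected set $K$, let $t(K)<q$ be the last time $t$ at which $K\subseteq\Gamma_t$.
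At that time $K$ avoids $X_t$. It also meets $X_{t+1}$, since otherwise it would stay contaminated. Hence $K\subseteq Q_{t(K)}$.
If $K\subseteq Q_s\setminus X_{s+1}$, then $K\subseteq\Gamma_{s+1}$. So $t(K)>s$, and $Q_{t(K)}$ is listed before $Q_s$.
\end{proof}

Unlike the nodes of a tree, the regions of a cover may cross.
We first make sure that intersecting with a later region never increases a boundary.
A vertex set is \emph{$r$-low} if it is contained in $R_j$ for some $j<r$.

\begin{lemma}
\label{lem:saturate}
If $G$ has an SCC-cover of order $k$, then it has an SCC-cover in which, for every $i$, we have $|\bd R_i|\le k$, $|T_i|\le (k^2+3k)/2$, and
\begin{equation}
\label{eq:sat}
|\bd(A\cap R_i)|\le|\bd A|\qquad\text{for every $i$-low set $A$.}
\end{equation}
\end{lemma}
\begin{proof}
We process $i=1,\ldots,\ell$ in this order.
While there is an $i$-low set $A$ with $|\bd(R_i\cup A)|<|\bd R_i|$, we replace $(R_i,T_i)$ by $(R_i\cup A,\,T_i\cup\bd R_i)$.
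Consider a strongly connected subset of $R_i\cup A$ that avoids $T_i\cup\bd R_i$.
By Observation~\ref{obs:basic}(d), it lies in $R_i\setminus T_i$ or in $A$, and in both cases it is $i$-low.
Since regions only grow, the sequence remains an SCC-cover.
Each replacement decreases $|\bd R_i|$, so $T_i$ gains at most $k+(k-1)+\cdots+1$ vertices.
When no replacement applies, Observation~\ref{obs:basic}(a) gives~\eqref{eq:sat}.
Later iterations change neither $R_i$ nor the $i$-low sets.
\end{proof}

\subsection{SCC-trees of small height}
\label{sec:lowtrees}

A cover also yields a shallow SCC-tree, and this limits the size of the gap in Theorem~\ref{thm:kelly}.
The argument is the usual one with balanced separators~\cite{Gru12}. We include it for completeness.

\begin{lemma}
\label{lem:log}
If a digraph $G$ with $n$ vertices has an SCC-cover of order $k$, then $\kw(G)\le 2k(\log_2 n+1)$.
\end{lemma}
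\begin{proof}
Let $S$ be strongly connected, and call a strongly connected subset of $S$ \emph{large} if it has more than $|S|/2$ vertices.
Let $R_i$ be the first region that contains a large set.
Any two large sets intersect, so every large set meets $R_i$. It therefore meets $\bd R_i$, or else it lies in $R_i$ and meets $T_i$.
Using these at most $2k$ vertices as split vertices, we halve the size of the components within $2k$ levels.
Thus the SCCs of $G$ have SCC-trees with at most $2k(\log_2 n+1)$ nodes on any path from a root to a leaf.

Order the trees, and the children of each node, topologically, and let $\prec$ be the resulting preorder on split vertices.
A path that starts and ends in the vertex set of a node, and avoids the proper ancestors of that node, stays in this set.
Hence a path from $v$ that avoids the proper ancestors of $v$ cannot end in an earlier tree, or in an earlier sibling subtree of $v$ or of one of its ancestors.
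So $\supp_\prec(v)$ contains only proper ancestors of $v$, and Theorem~\ref{thm:order} applies.
\end{proof}

\section{A monotone strategy for general digraphs}
\label{sec:strategy}

In this section we show how to descend an SCC-cover monotonically. There are two difficulties.
First, the robber may run out of a region while the cops are landing on its boundary. We deal with this in Section~\ref{sec:sweep}.
Second, cops that were placed earlier may stand inside the next region, where the robber can still reach them. They cannot be lifted, so we must keep them from accumulating. We do this in Section~\ref{sec:descent}.

\subsection{Sweeping a chain}
\label{sec:sweep}

The next lemma confines the robber to one of several given sets, and controls where the leftover cops stand.

\begin{lemma}
\label{lem:sweep}
Let $H$ be a digraph, let $\emptyset=S_0\subseteq S_1\subseteq\cdots\subseteq S_m=V(H)$, and let $E_1,\ldots,E_m\subseteq V(H)$.
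Suppose that $|\bd_H S_j|\le b$, $|\bd_H E_j|\le e$, and $S_j\setminus S_{j-1}\subseteq E_j$ for all $j\ge1$.
Starting from $V(H)$, in at most $2m$ steps of cost at most $4b+2e$, the cops can catch the robber or reach a territory $P$ such that, for some $p,s\in\{1,\ldots,m\}$,
\[
P\subseteq E_p\cap S_s,\qquad |\bd_H P\cap E_p|\le 2b+e,\qquad \bd_H P\cap E_p\cap S_{s-1}=\emptyset .
\]
\end{lemma}
\begin{proof}
All boundaries in this proof are taken in $H$.
Let $L_j=S_j\setminus S_{j-1}$ be the $j$th \emph{layer}, and let $Y_j=\bd S_{j-1}\cap L_j$.
The cops keep a tuple $(p,s,t,M)$, where $0\le t<s\le m$, $Y_s\subseteq M\subseteq L_s$, and $|M|\le b+e$. The tuple determines the sets
\[
Q=S_t\cup(E_p\cap S_s),\qquad Z=(Y_t\cup\bd E_p)\cap(L_t\setminus E_p),
\]
where $Z=\emptyset$ if $t=0$. The invariant for the current territory $P$ is
\begin{equation}
\label{eq:sweepinv}
P\subseteq Q\qquad\text{and}\qquad\bd P\cap Q\subseteq M\cup Z .
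\end{equation}
It holds initially for $(m,m,m-1,Y_m)$, where $P=Q=V(H)$.

If $t=0$, the cops stop. Then $P\subseteq Q=E_p\cap S_s$.
A vertex of $\bd P\cap E_p$ lies in $M$ if it belongs to $S_s$, and in $\bd S_s$ otherwise.
The set $M\cup\bd S_s$ has at most $2b+e$ vertices and avoids $S_{s-1}$, as required.

If $t\ge1$, the cops delete $M\cup Z$. By~\eqref{eq:sweepinv} and Observation~\ref{obs:basic}(b,c),
\[
\bd P\cup M\cup Z\subseteq \bd S_t\cup\bd S_s\cup\bd S_{t-1}\cup\bd E_p\cup M,
\]
so the cost is at most $4b+2e$.
Unless he is caught, the robber chooses a vertex $v$ and obtains a territory $P'\subseteq Q$ with $\bd P'\cap Q\subseteq M\cup Z$. We distinguish two cases.

\emph{Case 1: $v\notin L_t\setminus E_p$.}
Then $v$ belongs to $Q'=Q\setminus(L_t\setminus E_p)=S_{t-1}\cup(E_p\cap S_s)$.
An edge from $Q'$ to $Q\setminus Q'$ has its tail in $S_{t-1}$ or in $E_p$, so its head is in $Z$. Hence $P'\subseteq Q'$.
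Since $Z$ avoids $Q'$, we have $\bd P'\cap Q'\subseteq M$. Thus~\eqref{eq:sweepinv} holds for $(p,s,t-1,M)$.

\emph{Case 2: $v\in L_t\setminus E_p$.}
Then $v$ belongs to $Q'=Q\setminus L_s=S_t\cup(E_p\cap S_{s-1})$.
An edge from $Q'\subseteq S_{s-1}$ to $L_s$ has its head in $Y_s\subseteq M$. Hence $P'\subseteq Q'$.
Since $M$ avoids $Q'$, we have $\bd P'\cap Q'\subseteq Z$.
If $s-1>t$, then~\eqref{eq:sweepinv} holds for $(p,s-1,t,Y_{s-1})$.
If $s-1=t$, then $Q'=S_t=S_{t-1}\cup(E_t\cap S_t)$, and~\eqref{eq:sweepinv} holds for $(t,t,t-1,Y_t\cup Z)$.
This tuple is admissible, because $Y_t\cup Z$ is a subset of $L_t$ and of $Y_t\cup\bd E_p$.

Every step decreases $s+t$, so there are at most $2m$ steps.
\end{proof}

\subsection{Descending the cover}
\label{sec:descent}

Suppose that $G$ has an SCC-cover of order $k$. Fix a cover as in Lemma~\ref{lem:saturate}, and let $\beta=10k+4$.
The cops play in rounds. At the start of a round they have a territory $P$, an index $r$, a vertex set $F$, and sets $\emptyset=B_0\subseteq B_1\subseteq\cdots\subseteq B_{r-1}$.
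The set $F$ is the intersection of the regions chosen so far, and $J=\bd P\cap F$ is the set of cops that stand inside it.
We maintain the following invariants.

\begin{enumerate}[({I}1)]
\item $P\subseteq F$ and $|\bd F|\le k$. Also, $|\bd(A\cap F)|\le|\bd A|$ for every $r$-low set $A$.
\item $|J|\le(2k+1)\beta$. Also, $|A\cap J|\le 2\beta\,|\bd A|$ for every $r$-low set $A$.
\item $|\bd B_j|\le 2k+1$ and $B_j\setminus B_{j-1}\subseteq R_j$ for $1\le j<r$. Also, $P\setminus B_{r-1}\subseteq R_r$.
\end{enumerate}

They hold initially with $P=F=V$, $r=\ell$, and all $B_j$ empty.
The central one is the second part of (I2), which says that no region still to come contains more than $2\beta k$ cops.
To preserve it, we find the places where the inequality may be nearly tight, and we leave no new cops there.

\paragraph*{Cores.}
Let $\varphi(A)=\beta|\bd A|-|A\cap J|$. This function is submodular by Observation~\ref{obs:basic}(a), and $\varphi(\emptyset)=0$.
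For $1\le j<r$, the \emph{core} $C_j$ is a subset of $R_j$ that minimizes $\varphi$ and, subject to this, has maximum size.
Let $D_0=\emptyset$ and $D_j=C_1\cup\cdots\cup C_j$.

\begin{lemma}
\label{lem:core}
The following hold for $1\le j<r$.
\begin{enumerate}[(a)]
\item $|\bd D_j|\le 2k+1$.
\item If $A\subseteq R_j$ and $A\not\subseteq C_j$, then $|A\cap J|\le 2\beta|\bd A|-\beta$.
\end{enumerate}
\end{lemma}
\begin{proof}
Since $D_{j-1}\cap C_j\subseteq R_j$, we have $\varphi(D_{j-1}\cap C_j)\ge\varphi(C_j)$.
Submodularity gives $\varphi(D_j)\le\varphi(D_{j-1})$, and so $\varphi(D_j)\le0$ by induction.
Hence $\beta|\bd D_j|\le|J|\le(2k+1)\beta$, which proves (a).

For (b), let $A'=A\cap C_j$ and $\delta=|\bd A|-|\bd A'|$.
The choice of $C_j$ implies $\varphi(A\cup C_j)>\varphi(C_j)$, so $\varphi(A')<\varphi(A)$ by submodularity. This means that
\[
0\le|A\cap J|-|A'\cap J|<\beta\delta ,
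\]
and in particular $\delta\ge1$. Applying (I2) to the $r$-low set $A'$, we get
\[
|A\cap J|<2\beta|\bd A'|+\beta\delta=2\beta|\bd A|-\beta\delta\le 2\beta|\bd A|-\beta .\qedhere
\]
\end{proof}

\paragraph*{Playing a round.}
As in an SCC-tree, the cops delete some split vertices and pass to the strongly connected components that remain.
However, they do so only outside $D_{r-1}\cup B_{r-1}$, since this set is already divided into $r$-low layers.

\begin{enumerate}
\item Let $U=P\setminus(D_{r-1}\cup B_{r-1})$.
Let $W$ be a smallest vertex set that meets every strongly connected subset of $U$ that is not $r$-low. Note that $W\subseteq U$.
The cops delete $W$. If $r=1$, then $W=U=P$ and the robber is caught.
If he is not caught, let $P_1$ be the new territory and let $H=G[P_1]$.

\item The cops form a chain $\emptyset=S_0\subseteq\cdots\subseteq S_m=P_1$. It begins with the intersections of $P_1$ with
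\[
D_0,\ D_1,\ \ldots,\ D_{r-1},\ \ D_{r-1}\cup B_1,\ \ldots,\ D_{r-1}\cup B_{r-1},
\]
repetitions included.
It continues by adding the SCCs of $G[P_1\cap U]$ one at a time, in an order in which no edge leads from an earlier SCC to a later one.
Every layer $S_q\setminus S_{q-1}$ is $r$-low. For the first part of the chain this follows from $C_j\subseteq R_j$ and (I3), and for the SCCs it holds because they avoid $W$.
For each layer, the cops choose a region $R_j$ with $j<r$ that contains it, and set $E_q=R_j\cap P_1$.

\item The cops apply Lemma~\ref{lem:sweep} in $H$ with $b=4k+2$ and $e=k$.
The bound $b$ is valid by Lemma~\ref{lem:core}(a) and (I3), because adding an SCC in the stated order creates no new boundary vertex in $H$.
If the robber is not caught, they obtain a territory $P'$ and indices $p$ and $s$. Let $R_i$, with $i<r$, be the region that was chosen for $E_p$.

\item The next round starts with the territory $P'$ and with
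\[
r'=\min\{i,s\},\qquad F'=F\cap R_i,\qquad B'_j=D_j\quad(0\le j<r').
\]
\end{enumerate}

\begin{lemma}
\label{lem:round}
We have $|W|\le(k^2+3k)/2$. If the robber is not caught during the round, then $1\le r'<r$, and (I1)--(I3) hold for the next round.
\end{lemma}
\begin{proof}
By (I3) we have $U\subseteq R_r$, so $T_r$ is a candidate for $W$. This gives the bound on $|W|$.
Suppose that the robber is not caught. Clearly $1\le r'\le i<r$.

For (I1), we have $P'\subseteq P\cap R_i\subseteq F'$.
The set $R_i$ is $r$-low, so $|\bd F'|\le|\bd R_i|\le k$.
If $A$ is $r'$-low, then $A$ is $i$-low and $A\cap R_i$ is $r$-low. By the old (I1) and~\eqref{eq:sat},
\[
|\bd(A\cap F')|\le|\bd(A\cap R_i)|\le|\bd A| .
\]

For (I2), note that $\bd P'\subseteq\bd P_1\cup\bd_H P'\subseteq\bd P\cup W\cup\bd_H P'$. Hence $J'=\bd P'\cap F'$ satisfies
\[
J'\subseteq(J\cap R_i)\cup I,\qquad\text{where } I=(W\cup\bd_H P')\cap R_i .
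\]
We claim that $|I|\le\beta$ and that $I$ avoids $D_{r'-1}$.

A strongly connected set that meets $R_i$ and is not $r$-low must meet $\bd R_i$.
So $(W\setminus R_i)\cup\bd R_i$ is also a candidate for $W$, and the minimality of $W$ implies $|W\cap R_i|\le k$.
Lemma~\ref{lem:sweep} gives $|\bd_H P'\cap R_i|\le 2b+e=9k+4$. Thus $|I|\le\beta$.
The set $W$ avoids $D_{r-1}\supseteq D_{r'-1}$.
The set $\bd_H P'\cap R_i$ lies in $P_1$ and avoids $S_{s-1}$, which contains $S_{r'-1}=D_{r'-1}\cap P_1$. This proves the claim.

The old (I2), applied to $R_i$, now gives $|J'|\le 2\beta k+\beta$.
Let $A\subseteq R_j$ with $j<r'$.
If $A\subseteq C_j$, then $A$ avoids $I$, and so $|A\cap J'|\le|A\cap J|\le2\beta|\bd A|$.
Otherwise, Lemma~\ref{lem:core}(b) gives $|A\cap J'|\le|A\cap J|+\beta\le2\beta|\bd A|$.

For (I3), the conditions on the sets $B'_j$ follow from Lemma~\ref{lem:core}(a) and $C_j\subseteq R_j$.
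It remains to show that $P'\setminus D_{r'-1}\subseteq R_{r'}$.
If $r'=i$, this holds because $P'\subseteq R_i$.
Otherwise $r'=s<r$. Then $P'\subseteq S_s\subseteq D_s$, and so $P'\setminus D_{s-1}\subseteq C_s\subseteq R_s$.
\end{proof}

\paragraph*{Number of cops.}
The index $r$ decreases in every round, so the robber is caught within $\ell$ rounds.
At the start of a round we have $\bd P\subseteq\bd F\cup J$, and hence $|\bd P|\le k+(2k+1)\beta$.
Deleting $W$ costs at most $|\bd P|+|W|$, which also bounds $|\bd P_1|$.
A step of the sweep costs at most $4b+2e=18k+8$ in $H$, and at most $|\bd P_1|$ more in $G$.
Every step therefore costs at most
\[
k+(2k+1)(10k+4)+\frac{k^2+3k}{2}+18k+8\ \le\ 21k^2+39k+12 .
\]
By Lemma~\ref{lem:territory}, this bounds the DAG-width of every digraph with an SCC-cover of order $k$.
Together with Lemma~\ref{lem:cover}, we obtain Theorem~\ref{thm:main}.

\paragraph*{Refuges.}
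Suppose that $G$ has a $k$-refuge $\mathcal{F}$ and an SCC-cover of order $k$.
If $R_i$ is the first region that contains a member of $\mathcal{F}$, then $R_i\setminus T_i$ contains none, a contradiction.
So by Lemma~\ref{lem:cover}, a $k$-refuge implies that $k$ cops cannot win the visible game, and hence that $\dagw(G)>k$.

If $G$ has no $k$-refuge, we build a cover greedily.
Let $\mathcal{F}$ consist of the strongly connected sets that lie in no region chosen so far.
If $\mathcal{F}$ is nonempty, there are $R$ and $T$ with $|\bd R|\le k$ and $|T|\le k$ such that $R$ contains a member of $\mathcal{F}$ and $R\setminus T$ does not.
We append $(R,T)$, which makes $\mathcal{F}$ smaller.
When $\mathcal{F}$ is empty we append $(V,\emptyset)$, and we have an SCC-cover of order $k$. This proves Corollary~\ref{cor:refuge}.

\section{Digraphs of large Kelly-width}
\label{sec:kelly}

We construct the digraphs of Theorem~\ref{thm:kelly} top-down along a tree, with one split vertex for each node.
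Against a visible robber, the cops can replace two old positions by a single vertex that leads to both, and they choose this vertex after seeing which subtree he enters.
A monotone inert strategy must instead commit to one order of all the vertices.
We arrange that, for every order, there is a branch on which all of these replacement vertices come too late to help.

\paragraph*{Construction.}
Fix $d\ge1$. A \emph{group} is a set of $2d+1$ vertices.
We define a rooted tree whose leaves have depth $d+1$, where the root has depth $0$.
Each node $u$ creates a new \emph{split vertex} $c_u$ and a new group $H_u$. It also receives a group $I_u$ and a vertex $a_u\notin I_u$.
For the root, these are a new group and a new vertex, none of whose vertices has outgoing edges.

A node $u$ of depth at most $d$ has $2(2d+1)$ children.
For each of the two ways to name the groups $I_u$ and $H_u$ as $I'$ and $I''$, and for each $a\in I''$, there is a child $u'$ with $I_{u'}=I'$ and $a_{u'}=a$.
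The digraph $G_d$ has the following edges for every node $u$:
\begin{itemize}
\item from each vertex of $H_u$ to $c_u$ and to $a_u$;
\item from $c_u$ to $a_u$, to each vertex of $I_u$, and to $c_{u'}$ for each child $u'$ of $u$.
\end{itemize}
The tree has at most $2(4d+2)^{d+1}$ nodes, so $G_d$ has $2^{O(d\log(d+1))}$ vertices.

\begin{lemma}
\label{lem:five}
The cops can catch the robber in $G_d$ with steps of cost at most $5$.
\end{lemma}
\begin{proof}
Let $V_u$ be the union of $\{c_w\}\cup H_w$ over all nodes $w$ in the subtree of $u$, and let $A_u=V_u\cup I_u$.
Every child $u'$ of $u$ satisfies $I_{u'}\cup\{a_{u'}\}\subseteq I_u\cup H_u$. By induction from the leaves, $\bd V_u\subseteq I_u\cup\{a_u\}$.
The boundary of $I_u$ is empty, or it is $\{c_w,a_w\}$ for the proper ancestor $w$ with $I_u=H_w$.
Neither $a_u$ nor a vertex of $\bd I_u$ belongs to $A_u$. Thus $|\bd A_u|\le3$, and no vertex of $I_u\cup H_u$ has an out-neighbor in $A_u\setminus\{c_u\}$.

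The cops maintain a node $u$ such that the territory $P$ satisfies $P\subseteq A_u$ and $\bd P\cap A_u=\emptyset$. This implies $|\bd P|\le3$.
They establish it for the root $u$ by deleting $a_u$.
Given such a node $u$, they delete $c_u$, at cost at most $4$.
If the robber chooses a vertex of $I_u\cup H_u$, this vertex is his whole territory, and they delete it at cost at most $3$.
Otherwise he chooses a vertex of $V_{u'}$ for a child $u'$, and his territory is contained in $A_{u'}\cup\{a_{u'}\}$.
The cops delete $a_{u'}$, at cost at most $5$.
The new territory lies in $A_{u'}$, and its boundary lies in $\bd P\cup\{c_u,a_{u'}\}$.
Since $A_{u'}\subseteq A_u\setminus\{c_u,a_{u'}\}$, the invariant holds for $u'$.
At a leaf, only the first case can occur.
\end{proof}

\begin{lemma}
\label{lem:lower}
For every linear order $\prec$ on $V(G_d)$, some vertex has a support of size at least $d+1$.
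\end{lemma}
\begin{proof}
Suppose that all supports have size at most $d$. In particular, every vertex has at most $d$ smaller out-neighbors.
For a group $I$, let $\med(I)$ be its $(d+1)$st smallest vertex.
Since $c_u$ has edges to all vertices of $I_u$, we have $c_u\prec\med(I_u)$ for every node $u$.

We choose a path $u_0,\ldots,u_{d+1}$ from the root to a leaf, and write $c_j$, $H_j$, $I_j$, and $a_j$ for the objects of $u_j$.
Given $u_j$, name the groups $I_j$ and $H_j$ as $I'$ and $I''$ so that $\med(I')\prec\med(I'')$.
There are $d+1$ vertices $a\in I''$ with $a\succeq\med(I'')$, and each of them defines a child of $u_j$ that receives $I'$ and $a$.
At most $d$ of these children have a split vertex smaller than $c_j$. We let $u_{j+1}$ be one of the others. Then
\[
c_j\prec c_{j+1},\qquad \med(I_{j+1})\preceq\med(I_j),\qquad \med(I_{j+1})\prec a_{j+1}.
\]
Let $x=c_{d+1}$. It follows that $c_j\prec x$ for $0\le j\le d$, and that
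\[
x\prec\med(I_{d+1})\preceq\med(I_j)\prec a_j\qquad\text{for }1\le j\le d+1 .
\]

Call a vertex $y\succ x$ \emph{open} if there is a path from $x$ to $y$ whose internal vertices are all larger than $x$.
We show, for $j=d+1,d,\ldots,1$, that $a_j$ is open and that $I_j$ contains an open vertex.
For $j=d+1$ this holds because $x$ has edges to $a_{d+1}$ and to $\med(I_{d+1})$.
Assume that it holds for $j+1$, where $0\le j\le d$.
One of the groups $I_j$ and $H_j$ equals $I_{j+1}$, and the other contains $a_{j+1}$. So both contain an open vertex.
The open vertex of $H_j$ has an edge to $a_j$, and hence $a_j$ is open if $j\ge1$. This completes the induction.

We have seen that $H_j$ contains an open vertex for every $0\le j\le d$. This vertex has an edge to $c_j\prec x$.
Therefore $\supp_\prec(x)$ contains the $d+1$ vertices $c_0,\ldots,c_d$, a contradiction.
\end{proof}

By Lemmas~\ref{lem:five} and~\ref{lem:territory}, we have $\dagw(G_d)\le5$, and five cops win the inert game on $G_d$.
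By Lemma~\ref{lem:lower} and Theorem~\ref{thm:order}, we have $\kw(G_d)\ge d+2$.
This proves Theorem~\ref{thm:kelly}.

\section{Concluding remarks}

The two games, with and without monotonicity, define four parameters of a digraph.
Theorem~\ref{thm:main} shows that DAG-width is at most quadratic in each of the two unrestricted cop numbers. Both of these are at most the DAG-width (for the inert game, see~\cite{HK08}), so these three parameters are bounded on the same classes of digraphs.
Theorem~\ref{thm:kelly} separates Kelly-width from all three.

We do not know whether the bound of Theorem~\ref{thm:main} can be made linear. The best lower bound that we know of for the visible game remains the factor $4/3$ of~\cite{KO11}.
It also remains open whether bounded DAG-width allows Kelly-width $\Omega(\log n)$, which would match Lemma~\ref{lem:log}.

\end{document}
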